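\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\calG}{\mathcal G}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1|\!|\!|}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}

\begin{document}
\title[Reversal and amplification of Couette flow]{Reversal and amplification of Couette flow in the viscous, non-resistive magnetohydrodynamics equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Couette flow in a constant magnetic field is nonlinearly unstable at the level of the velocity for the two-dimensional viscous, non-resistive MHD equations. For every viscosity and field strength, analytic perturbations of size $\eps$ can produce velocity perturbations of size $\eps^{-2}$, reverse the shear, or amplify the vorticity by any prescribed factor. The instability is described by a wave equation for the mean flow, which we justify in the regime where the Lorentz force acts at leading order. As a consequence, a generic perturbation leads either to blow-up or to unbounded vorticity.
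\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the long-time effect of a weak perturbation on a viscous, perfectly conducting shear flow. The velocity $V$ and the magnetic field $B$ solve the non-resistive magnetohydrodynamics (MHD) equations
\begin{equation}\label{MHD}
\begin{aligned}
\p_tV+V\cdot\nabla V+\nabla\Pi&=\nu\Delta V+B\cdot\nabla B,\\
\p_tB+V\cdot\nabla B&=B\cdot\nabla V,\\
\nabla\cdot V=\nabla\cdot B&=0,\qquad (x,y)\in\T\times\R .
\end{aligned}
\end{equation}
Here $\nu>0$ is the viscosity and $\Pi$ is the total pressure. We write $\nabla^\perp=(-\p_y,\p_x)$ and denote the current by $j=\nabla^\perp\cdot B$. For $\alpha\in\R$ we consider perturbations of Couette flow and a constant field,
\[
V=(y,0)+v,\qquad B=(\alpha,0)+b .
\]
For integers $n\ge3$, the usual energy method gives a unique maximal solution with $(v,b)\in C_tH^n$, which continues as long as its $H^3$ norm is bounded. It is not known whether small smooth data always give global solutions. Besides Sobolev spaces we use the Gevrey and analytic norms
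\[
\|f\|_{\calG^{s,\lambda}}=\|e^{\lambda(|k|+|\eta|)^s}\hat f(k,\eta)\|_{L^2},\quad 0<s\le1,\qquad \calG^\lambda=\calG^{1,\lambda}.
\]

With positive resistivity, this stationary state is known to be globally stable in several parameter regimes, for perturbations that are small in terms of the dissipation \cite{Liss,Dolce,K1,WYZ,ZZ}. For ideal MHD, Knobel \cite{K2} proved stability up to times $\eps^{-1}$ for Gevrey data of size $\eps$. The system \eqref{MHD} was studied by Dolce, Knobel and Zillinger \cite{DKZ}, whose work is our starting point. For $\alpha=\nu=1$ and $s>\frac13$ they control $\calG^{s,\lambda}$ perturbations up to times of order $\eps^{-2/3}$, and they show that the current can grow like $\eps t^2$. At the end of that interval the current is large, but $v$ and $b$ are still small. This leaves open whether the growth ever destroys the Couette flow itself. Our first result shows that it does.

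\begin{thm}[Instability]\label{thm:inst}
Let $\nu>0$, $\alpha\in\R$, $\lambda>0$ and $R\ge2$. There are $c,C,\eps_0>0$ with the following property. For every $0<\eps\le\eps_0$ and each of the conditions
\begin{enumerate}
\item[(i)] $\p_yV^x\le-c$ \quad (reversal),
\item[(ii)] $\p_yV^x\ge R$ and $|\nabla^\perp\cdot V|\ge R$ \quad (amplification),
\end{enumerate}
there are initial data with $\|(v,b)(0)\|_{\calG^\lambda}\le\eps$, a time $c\eps^{-4}\le T\le C\eps^{-4}$ and an interval $I$ of length $c\eps^{-2}$, such that the solution is smooth on $[0,T]$ and satisfies the condition on $\{T\}\times\T\times I$. In both cases
\[
\|v(T)\|_{L^\infty}\ge c\eps^{-2},\qquad \|b(T)\|_{L^\infty}\ge c\eps^{-2},\qquad \|j(T)\|_{L^\infty}\ge c\eps^{-6}.
\]
\end{thm}

This follows from a description of all solutions with slowly modulated analytic data. Let $\psi_{in},\phi_{in}\in\calG^{\lambda_{in}}$, $\lambda_{in}>0$, be real profiles with zero average in the first variable, and take
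\begin{equation}\label{data}
v(0)=\mu\nabla^\perp\big(\psi_{in}(x,hy)\big),\qquad b(0)=\mu\nabla^\perp\big(\phi_{in}(x,hy)\big),\qquad h\ll\mu\ll1 .
\end{equation}
In the frame of the shear, the linearized dynamics drive the magnetic potential to a limiting profile $\phi_\infty(z,Y)$. It depends linearly on the data and is defined in Lemma \ref{lem:lin}. We set
\[
g(Y)=\frac1{2\pi}\int_\T(\p_z\phi_\infty)^2\,dz
\]
and consider the \emph{effective equation}
\begin{equation}\label{eff}
\p_\tau\bar u=\p_Y(g\bar w),\qquad \p_\tau\bar w=1+\p_Y\bar u,\qquad (\bar u,\bar w)|_{\tau=0}=0 .
\end{equation}
Thus $\bar w_{\tau\tau}=(g\bar w)_{YY}$. The function $\bar w$ is the accumulated shear, and pure Couette flow corresponds to $\bar w=\tau$. The solution of \eqref{eff} is global, and
\[
\tau_c=\inf\{\tau>0:\ \inf\nolimits_Y\bar w(\tau,Y)\le0\}\in(0,\infty]
\]
is the first time at which the accumulated shear is completely undone somewhere.

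\begin{thm}[Effective dynamics]\label{thm:eff}
Let $\nu>0$, $\alpha\in\R$ and $0<\tau_*<\tau_c$. There are $C,\mu_0>0$ such that for all $0<\mu,\delta\le\mu_0$ and $h=\mu\delta^4$, the solution with data \eqref{data} is smooth on $[0,T]$, where $T=\tau_*/(\mu h)$. There is a phase $S(t,y)$ such that, with $(\tau,z,Y)=(\mu ht,\,x-S(t,y),\,hy)$,
\[
|\nabla V-\bar w_\tau\,e_1\otimes e_2|+|hv-\bar u\,e_1|+|hB-\bar w\,\p_z\phi_\infty\,e_1|+|\mu h^2j-\bar w^2\p_z^2\phi_\infty|\le C(\mu+\delta)
\]
on $[0,T]\times\T\times\R$. Here $(\nabla V)_{il}=\p_lV^i$.
\end{thm}

Finally, the instability is generic.

\begin{thm}[Generic growth]\label{thm:gen}
Let $X$ be the space of divergence-free pairs $(v,b)$ in $H^n$, for an integer $n\ge4$, or in $\calG^{s,\lambda}$. For all data in a residual subset of $X$, either the solution blows up in finite time, or it is global and
\[
\limsup_{t\to\infty}\ \min\big(\|v(t)\|_{L^\infty},\|b(t)\|_{L^\infty},\|\nabla^\perp\cdot v(t)\|_{L^\infty}\big)=\infty .
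\]
In the second case, moreover, $\inf_{x,y}\p_yV^x(t)<0$ for arbitrarily large $t$.
\end{thm}

Some remarks are in order.
\begin{itemize}
\item To our knowledge, no earlier result shows that arbitrarily small analytic perturbations of Couette flow in MHD change the shear at order one. In the related instabilities of \cite{DM,BBCD,K2,DKZ}, derivatives of the solution grow while the velocity stays close to the background. For the Navier--Stokes equations, (ii) is excluded by the maximum principle for the vorticity.
\item Reversal requires no tuning. It occurs for every pair of profiles with $g\not\equiv0$ and $\int Y^2g\,dY<\infty$; see Proposition \ref{prop:rev}.
\item It is a classical idea in physics that a small-scale magnetic field acts on large scales like an elastic medium \cite{Mof,OP,HSB}. Its feedback on a shear is studied in a quasilinear model in \cite{GMT}. Theorem \ref{thm:eff} derives such a law from the full equations, for a small-scale field created by the flow itself.
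\item The main difficulty is that $\nabla B$ reaches size $\mu^{-1}h^{-2}$, on a time interval of length $(\mu h)^{-1}$. We construct an approximate solution with error $e^{-cM/(\mu h)}$, where $M$ is as large as we like. We then show that disturbances of it grow at most like $e^{C_0t}$, with $C_0$ independent of $\mu$, $h$ and $M$. No analysis of echo chains is needed.
\item Several tools are borrowed. The good unknown is from \cite{DKZ}, and the frame following the mean flow is from \cite{BM}. Analytic norms with decreasing radius are used as in \cite{LO}. Beating a crude growth bound by a very accurate approximation goes back to \cite{Gre}, and exponentially accurate averaging to \cite{Nei}. The displacement variable is that of \cite{FR}; see \cite{LXZ,CHZ} for Lagrangian methods for \eqref{MHD}. Baire arguments for growth appear in \cite{Hani,DE,AS}.
\item We do not claim that the time $\eps^{-4}$ is optimal. We also do not describe data $\eps(v_0,b_0)$ with a fixed profile, or decide between the two alternatives in Theorem \ref{thm:gen}.
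\end{itemize}

The article is organized as follows.
\begin{itemize}
\item Section \ref{sec:lin} introduces the unknowns and the limiting profile.
\item Section \ref{sec:short} treats an initial time interval and then the effective equation.
\item Section \ref{sec:boot} contains the bootstrap argument and proves Theorem \ref{thm:eff}.
\item Section \ref{sec:inst} proves Theorems \ref{thm:inst} and \ref{thm:gen}.
\end{itemize}

\section{Linear Dynamics and Adapted Unknowns}\label{sec:lin}

In Sections \ref{sec:lin}--\ref{sec:boot}, the constants $c,C$ and those implicit in $\lesssim$ depend only on $\nu$, $\alpha$, $\tau_*$ and the profiles. We write $f_0$ for the average in $z$, with $f_{\neq}=f-f_0$, and we normalize the measure on $\T$. The frequency dual to $(z,Y)$ is $\zeta=(k,\eta)$, and $|\zeta|=|k|+|\eta|$.

Given $S(t,y)$, let $z=x-S$, $Y=hy$ and $p=\p_yS$. In these variables $\nabla$ becomes $\nabla_p=(\p_z,h\p_Y-p\p_z)$ and $\Delta$ becomes $\Delta_p=\nabla_p\cdot\nabla_p$. Moreover
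\[
\nabla^\perp f\cdot\nabla f'=h\{f,f'\},\qquad \{f,f'\}=f_zf'_Y-f_Yf'_z .
\]
We write
\[
V=(U,0)+\mu\nabla^\perp\psi,\qquad B=(\alpha,0)+\mu\nabla^\perp\phi,\qquad U=y+h^{-1}u(t,Y),
\]
with $\psi_0=0$, and we put $\omega=\Delta_p\psi$ and $\tilde U=U-\p_tS$. The induction equation, the nonzero modes of the vorticity equation and the averaged momentum equation become
\begin{equation}\label{sys}
\begin{aligned}
(\p_t+\tilde U\p_z)\phi&=\alpha\psi_z-\mu h\{\psi,\phi\},\\
(\p_t+\tilde U\p_z)\omega&=\Delta_p(\nu\omega+\alpha\phi_z)+hu_{YY}\psi_z+\mu h\big(\{\phi,\Delta_p\phi\}-\{\psi,\omega\}\big)_{\neq},\\
\p_tu&=\nu h^2u_{YY}+\mu h\,\p_Y\Sigma,
\end{aligned}
\end{equation}
where
\begin{equation}\label{Sigma}
\Sigma=\mu hp\,(\phi_z^2-\psi_z^2)_0-\mu h^2(\phi_z\phi_Y-\psi_z\psi_Y)_0 .
\end{equation}
We also use $\gamma=\nu\p_z^{-1}\omega+\alpha\phi_{\neq}$, which is $\p_z^{-1}\Delta_p$ applied to the good unknown of \cite{DKZ}. It solves
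\begin{equation}\label{gamma}
\begin{aligned}
(\p_t+\tilde U\p_z)\gamma&=\nu\Delta_p\gamma+\mathcal N,\\
\mathcal N&=\nu hu_{YY}\psi+\nu\mu h\,\p_z^{-1}\big(\{\phi,\Delta_p\phi\}-\{\psi,\omega\}\big)_{\neq}+\alpha\big(\alpha\psi_z-\mu h\{\psi,\phi\}\big)_{\neq}.
\end{aligned}
\end{equation}

In the frame $S=ty$ we have $p=t$, and $-\Delta_t$ has symbol $d^2$, where $d(t,\zeta)=(k^2+(h\eta-kt)^2)^{1/2}$. For $k\ne0$, $h\le1$ and $t'\le t$, elementary computations give
\begin{equation}\label{d}
d\ge|k|,\qquad d\gtrsim\frac{\jb t}{\jb\zeta},\qquad \int_{t'}^td^2\ge\tfrac14(t-t')\,d(t,\zeta)^2 .
\end{equation}
In this frame, the linearized equations for $k\neq0$ are
\begin{equation}\label{lin}
\p_t\hat\psi=-\Big(\nu d^2+2\frac{\p_td}{d}\Big)\hat\psi+i\alpha k\hat\phi,\qquad \p_t\hat\phi=i\alpha k\hat\psi .
\end{equation}
The mode $k=0$ of $\phi$ is constant under the linearized evolution.

\begin{lemma}\label{lem:lin}
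Let $0\le h\le1$ and $m=|\hat\psi_{in}|+|\hat\phi_{in}|$.
\begin{enumerate}
\item[(i)] The forward solution operator of \eqref{lin} is bounded, uniformly in $h$, $\zeta$ and the initial and final times.
\item[(ii)] For $h=0$ the limit $\hat\phi_\infty=\lim_{t\to\infty}\hat\phi(t)$ exists, and $|\hat\phi_\infty|\lesssim m$. For every $h$,
\[
|\hat\phi(t)-\hat\phi_\infty|\lesssim\jb\zeta^2\big(\jb t^{-1}+ht\big)m .
\]
\item[(iii)] There are real linear combinations $c_1(z),c_2(z)$ of $\cos z$ and $\sin z$ such that the profiles $(\psi_{in},\phi_{in})=\Theta(Y)(c_1,c_2)$ give $\phi_\infty=\Theta(Y)\cos z$, for any $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\tilde t=t-h\eta/k$ we have $d^2=k^2(1+\tilde t^2)$ and $\p_td/d=\tilde t/(1+\tilde t^2)$. The coupling is skew, so
\[
\tfrac12\p_t(|\hat\psi|^2+|\hat\phi|^2)=-(\nu d^2+2\p_td/d)|\hat\psi|^2\le\mathbf 1_{\nu\tilde t^2\le1}|\hat\psi|^2 .
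\]
This gives (i).

For $h=0$ we have $\p_td\ge0$, so Duhamel's formula and \eqref{d} give $|\hat\psi|\lesssim\jb t^{-2}m$. Hence $\hat\phi$ converges, with error $\lesssim|k|\jb t^{-1}m$. The coefficient of $\hat\psi$ for $h>0$ differs from the one for $h=0$ by at most $Ch\jb\zeta^2\jb t$. By (i), the two solutions differ by at most $Cht\jb\zeta^2m$. This proves (ii).

For (iii), take $h=0$ and $k=1$, and start at a large time $t_0$ from $(\hat\psi,\hat\phi)=(0,1)$. The same bounds give $|\hat\phi_\infty-1|\lesssim t_0^{-1}$. Solving the ODE back to $t=0$ shows that the linear map $(\hat\psi,\hat\phi)(0)\mapsto\hat\phi_\infty$ is not zero, so it is onto. It does not depend on $\eta$, and the mode $k=-1$ follows by conjugation.
\end{proof}

\section{Short Time Stability and the Elastic Mechanism}\label{sec:short}

We split the evolution at the time $t_1=(\mu\delta)^{-1}$, and we put $\tau_1=\mu ht_1=\mu\delta^3$. Since $h=\mu\delta^4$,
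\begin{equation}\label{par}
h=\delta\tau_1,\qquad ht_1=\delta^3,\qquad \mu ht_1^2=\delta^2,\qquad \mu^2ht_1^3=\delta,\qquad t_1^{-4}=\mu^3h .
\end{equation}

\subsection{The perturbative time scale}
Up to time $t_1$ we use the frame $S=ty$, so that $\tilde U=u/h$.

\begin{prop}\label{prop:short}
There is $\lambda_1>0$ such that, for small $\mu$ and $\delta$, the solution exists on $[0,t_1]$ and satisfies, in the norm of $\calG^{\lambda_1}$ in $(z,Y)$,
\[
\|\phi\|+\jb t^2\|\psi\|\lesssim1,\qquad \|u\|\lesssim\delta\tau_1,\qquad \|\phi(t_1)-\phi_\infty\|\lesssim\delta,\qquad \|\gamma(t_1)\|\lesssim\mu h .
\]
\end{prop}

\begin{proof}
Let $\ell(t)=\frac14\lambda_{in}(2-t/t_1)$ and
\[
\tn f_s=\Big\|\sup_{t\le t_1}\jb\zeta^se^{\ell(t)|\zeta|}|\hat f(t,\zeta)|\Big\|_{L^2_\zeta}.
\]
We use two facts. First, $\int_0^te^{(\ell(t)-\ell(t'))|\zeta|}dt'\lesssim t_1/\jb\zeta$. So if $f$ is the Duhamel integral of $F$ for a propagator that is uniformly bounded at each frequency, then
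\begin{equation}\label{duh}
\tn f_s\lesssim t_1\tn F_{s-1}.
\end{equation}
Second, let $\zeta_+\ge\zeta_-$ be the numbers $\jb{\zeta_1},\jb{\zeta_2}$ in decreasing order, where $\zeta=\zeta_1+\zeta_2$. By Young's inequality, a bilinear multiplier bounded by $\zeta_+^i\zeta_-^2$ maps $\tn\cdot_s\times\tn\cdot_s$ to $\tn\cdot_{s-i}$, for $s\ge4$ and $i=0,1,2$. We also note that
\begin{equation}\label{tri}
d(\zeta_2)\le d(\zeta)+\min\big(d(\zeta_1),d(\zeta_2)\big)\le d(\zeta)+Ct_1\zeta_- .
\end{equation}
Set $Z=\tn{(\psi,\phi)}_5$.

\underline{The mean flow.} We regard $\tilde U$ as the quadratic function of $(\psi,\phi)$ that solves $\p_t\tilde U=\nu h^2\tilde U_{YY}+\mu\p_Y\Sigma$ with zero data. In the forcing $k_1+k_2=0$. By \eqref{tri}, its symbol is bounded by
\[
\mu^2h|\eta||k_1|d(\zeta_2)\lesssim\mu^2\big(ht_1|\eta|+h^2\eta^2\big)\zeta_-^2 .
\]
By \eqref{duh}, the first part contributes at most $C\mu^2ht_1^2Z^2$ to $\tn{\tilde U}_5$. The second part contributes at most $C\mu^2h^2t_1Z^2$ to $\tn{\tilde U}_4$. It contributes at most $C\mu^2Z^2$ to $\tn{\tilde U}_5$, because $h^2\eta^2\int_0^\infty e^{-\nu h^2\eta^2t}dt=\nu^{-1}$. Hence
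\begin{equation}\label{Ut}
\tn{\tilde U}_4\lesssim\delta t_1^{-1}Z^2,\qquad \tn{\tilde U}_5\lesssim Z^2 .
\end{equation}

\underline{The fixed point.} The pair $(\psi,\phi)$ solves \eqref{lin} with the forcing terms
\begin{align*}
F_\psi&=\Delta_t^{-1}\nabla_t\cdot\big(\mu h\{\phi,\nabla_t\phi\}-\mu h\{\psi,\nabla_t\psi\}+\psi_z\nabla_t\tilde U-\tilde U\nabla_t\psi_z\big)_{\neq},\\
F_\phi&=-\mu h\{\psi,\phi\}-\tilde U\phi_z .
\end{align*}
By \eqref{tri} and $d(\zeta)\geq1$ for $k\neq0$, all bracket terms have symbols $\lesssim\mu ht_1\zeta_+\zeta_-^2$. If $\zeta_1=(0,\eta_1)$ is the frequency of $\tilde U$, the last two terms of $F_\psi$ have symbol at most
\[
|k|\,\frac{d(\zeta_1)+d(\zeta_2)}{d(\zeta)}\le|k|+2h|\eta_1| .
\]
Therefore, by \eqref{par} and \eqref{Ut},
\[
\tn{(F_\psi,F_\phi)}_4\lesssim\mu ht_1Z^2+\big(\tn{\tilde U}_4+h\tn{\tilde U}_5\big)Z\lesssim\delta t_1^{-1}(Z^2+Z^3).
\]
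These bounds are multilinear, so they also hold for differences. By \eqref{duh} and Lemma \ref{lem:lin}(i), the Duhamel map is a contraction near the linear solution. The fixed point differs from the linear solution by at most $C\delta$ in $\tn\cdot_5$. Together with Lemma \ref{lem:lin}(ii) and \eqref{Ut}, this gives the bounds on $\phi$ and $u$.

\underline{Decay.} Suppose that $\p_tf=\nu\Delta_tf+F$, $f_0=0$ and $\|F\|_{\calG^\lambda}\le\sum_iK_i\jb t^{m_i}$. By \eqref{d}, for $\lambda'<\lambda$ the solution operator from $t'$ to $t$ maps $\calG^\lambda$ to $\calG^{\lambda'}$ with norm $\lesssim e^{-c(t-t')}(1+(t-t')\jb t^2)^{-2}$. Hence
\[
\|f\|_{\calG^{\lambda'}}\lesssim\jb t^{-4}\|f(0)\|_{\calG^\lambda}+\sum\nolimits_iK_i\jb t^{m_i-2}.
\]
We apply this twice, shrinking the radius a fixed number of times. In the equation for $\omega$ the forcing has size $\jb t^2$. So $\omega$ and $\gamma$ are bounded, and $\psi$ has size $\jb t^{-2}$. In \eqref{gamma}, the forcing $\mathcal N-\tilde U\gamma_z$ then has size $\mu h\jb t^2+\jb t^{-2}+\delta t_1^{-1}$. Thus $\gamma(t_1)$ has size $\mu h+t_1^{-4}+\delta t_1^{-3}\lesssim\mu h$.
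\end{proof}

\subsection{The main mechanism}
We first explain \eqref{eff} heuristically. For large $t$, viscosity makes $\psi$ negligible, and $\phi$ is frozen at $\phi_\infty$ in the frame that follows the mean flow. Then $B\approx\mu\,\p_z\phi_\infty\,(p,1)$, and the averaged Maxwell stress is $\mu^2gp$. This is Hooke's law, with strain $p$ and modulus $\mu^2g$. With $w=\mu hp$, formula \eqref{Sigma} gives $\Sigma\approx gw$. In the time variable $\tau=\mu ht$ the mean flow has viscosity $\nu\delta^4$, and dropping it yields \eqref{eff}.

For the rigorous analysis we use the norms
\[
\|f\|_s=\|A_s\hat f\|_{L^2},\qquad A_s=(1+\lambda|\zeta|)^se^{\lambda|\zeta|},\qquad \lambda=\lambda(\tau)=\lambda_0e^{-\kappa\tau},
\]
with inner products $\jb{\cdot,\cdot}_s$. We put $\theta=\lambda(\tau_*)$. The decrease of the radius gives
\begin{equation}\label{CK}
\tfrac12\tfrac{d}{d\tau}\|f\|_s^2+\kappa\big(\|f\|_{s+1/2}^2-\|f\|_s^2\big)\le\jb{f,f_\tau}_s .
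\end{equation}
Let $P$ denote the Fourier projection onto $|\zeta|\le N$.

\begin{lemma}\label{lem:wave}
There are $\kappa,\lambda_*>0$, depending only on $\phi_\infty$, with the following property. Let $\lambda_0\le\lambda_*$, $\tau_*>0$ and $\nu'\ge0$. Suppose that $u=Pu$ and $q=Pq$ solve
\[
u_\tau=\nu'u_{YY}+P\p_Y(gq+f),\qquad q_\tau=u_Y
\]
on a subinterval of $[0,\tau_*]$. Then there is an energy $E$, comparable to $\|(u,q)\|_3^2$, such that
\[
E_\tau+c\|(u,q)\|_{7/2}^2\le C\big(E+\|f\|_{7/2}^2\big).
\]
The constants may depend on $\lambda_0$ and $\tau_*$, but not on $N$ or $\nu'$.
\end{lemma}

\begin{proof}
Let $a=\p_z\phi_\infty$ and $\beta=aq$. Then $gq=(a\beta)_0$ and $\beta_\tau=au_Y$. Let $A=A_3(0,\eta)$ act in $Y$ only, and set
\[
E=\|Au\|_{L^2}^2+\|A\beta\|_{L^2}^2+\theta^2\|Aq\|_{L^2}^2 .
\]
Let $\mathcal D$ be the same expression with $|\p_Y|^{1/2}A$ in place of $A$. The terms $\mp\jb{aA\beta,Au_Y}$ cancel in $E_\tau$, so
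\[
\tfrac12E_\tau+\kappa\lambda\mathcal D\le\jb{[A,a]u_Y,A\beta}-\jb{[A,a]\beta,Au_Y}+\theta^2\jb{Au_Y,Aq}-\jb{Af,Au_Y}.
\]
Take $\lambda_*=\lambda_{in}/10$. By Lemma \ref{lem:A}(ii), applied for each $z$, the commutator terms are at most $C_a\lambda(\mathcal D+E)$, where $C_a$ depends only on $a$. The third term is at most $\theta\mathcal D\le\lambda\mathcal D$. The last is at most $\lambda\mathcal D+C\|f\|_{7/2}^2$. We choose $\kappa=C_a+3$.
\end{proof}

Apply the lemma with $\nu'=0$, $f=\tau g$ and zero data, and let $N\to\infty$. This yields a global solution of \eqref{eff}. It is unique, since $\int u^2+gq^2$ is conserved for the homogeneous system. Put $\bar q=\bar w-\tau$. Integrating \eqref{eff} in time, we find for each $\tau_*$ a radius $\bar\lambda>0$ such that
\begin{equation}\label{bar}
\|\bar u\|_{\calG^{\bar\lambda}}\lesssim\tau^2,\qquad \|\bar q\|_{\calG^{\bar\lambda}}\lesssim\tau^3\qquad\text{on }[0,\tau_*].
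\end{equation}
In particular $\tau_c>0$. If $\tau_*<\tau_c$, then by continuity
\begin{equation}\label{W}
W:=\bar w/\tau\ge c_0>0\qquad\text{on }(0,\tau_*]\times\R .
\end{equation}

\section{Non-Perturbative Times: Energy Functionals and Bootstrap}\label{sec:boot}

From time $t_1$ on, the frame follows the mean flow: $S(t_1,y)=t_1y$ and $\p_tS=U$. Then $\tilde U=0$, and $w=\mu hp$ satisfies $w_\tau=1+u_Y$ with $w(\tau_1)=\tau_1$.

We fix $\lambda_0\le\frac1{10}\min(\lambda_*,\lambda_1,\bar\lambda)$, small enough for Lemma \ref{lem:coer} below. We then take a large constant $M$ and set
\[
N=\frac{M}{\mu h},\qquad\text{so that}\qquad hN=M\delta t_1\le M\delta t .
\]
Thus, for small $\delta$, all modes with $|\zeta|\le N$ are far past their critical times. Constants that depend on $M$ are written $C_M$. The parameters $\mu$ and $\delta$ are chosen last, small in terms of $M$.

The \emph{truncated system} is obtained by applying $P$ to the right-hand sides of \eqref{sys} and defining $\psi=P\psi_{\neq}$ by $P\Delta_p\psi=\omega$. Its data are $P(\phi,\omega,u)(t_1)$, from Proposition \ref{prop:short}. We have $-\jb{\Delta_pf,f}_{L^2}\ge\|f\|_{L^2}^2$ whenever $f_0=0$. So $\psi$ is well defined, and the system is a locally Lipschitz ODE for $(\phi,\omega,u,w-\tau)$ in the range of $P$.

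For $t\geq t_1$, the symbols $\phi,\omega,\psi,\gamma,u,w,U,S$ now refer to this system. Equation \eqref{gamma} holds with $P$ on the right-hand side. We set
\[
\tilde\phi=\phi-\phi_\infty,\qquad \tilde u=u-P\bar u,\qquad q=w-\tau-P\bar q,
\]
and we define the approximate solution
\[
\psi^a=\Delta_p^{-1}\omega,\qquad V^a=(U,0)+\mu\nabla^\perp\psi^a,\qquad B^a=(\alpha,0)+\mu\nabla^\perp\phi .
\]
Theorem \ref{thm:eff} rests on two propositions.

\begin{prop}\label{prop:trunc}
For large $M$ and small $\mu,\delta$, the truncated system has a solution on $[t_1,T]$, and
\[
\|\tilde\phi\|_3+\tau^{-1}\|(\tilde u,q)\|_3\le C_M\delta,\qquad \|\gamma\|_2\lesssim\mu h,\qquad \|\psi\|_3+\|\p_t\phi\|_3\le C_Mt^{-2}.
\]
\end{prop}

\begin{prop}\label{prop:stab}
For large $M$ and small $\mu,\delta$, the solution of \eqref{MHD} with data \eqref{data} exists on $[0,T]$. On $[t_1,T]$ it satisfies $\|(V-V^a,B-B^a)\|_{H^3}\le e^{-1/(4h)}$.
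\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:eff}]
Fix $M$. For $t\le t_1$, Proposition \ref{prop:short} shows that $\nabla V-e_1\otimes e_2$, $hv$, $hB$ and $\mu h^2j$ are bounded by $C(\mu+\delta)$. By \eqref{bar}, so are $\bar w_\tau-1$, $\bar u$ and $\bar w$.

For $t\ge t_1$, Proposition \ref{prop:stab} allows us to replace $(V,B)$ by $(V^a,B^a)$. By Lemma \ref{lem:res} below, we may also replace $\psi^a$ by $\psi$. Up to errors of size $C\mu$, the four quantities $\nabla V$, $hv$, $hB$ and $\mu h^2j$ then equal
\[
(1+u_Y)\,e_1\otimes e_2,\qquad ue_1,\qquad w\phi_ze_1,\qquad w^2\phi_{zz}.
\]
Proposition \ref{prop:trunc} and $1+\bar u_Y=\bar w_\tau$ give the result.
\end{proof}

\subsection{Bounds for the truncated system}
Our bootstrap hypotheses are
\begin{equation}\label{B}\tag{B}
\|\tilde\phi\|_3+\tau^{-1}\|(\tilde u,q)\|_3\le\delta^{1/2},\qquad \|\gamma\|_2\le M\mu h .
\end{equation}
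By Proposition \ref{prop:short} and \eqref{bar}, at $t=t_1$ the two left-hand sides are at most $C\delta$ and $C\mu h$. So \eqref{B} holds initially if $M$ is large.

We use Lemma \ref{lem:A}(i) for all products. For $f=Pf$ we also use $\|f\|_{s+r}\lesssim N^r\|f\|_s$, $r\ge0$. Tails such as $(1-P)\bar q$ gain a factor $N^{-1}\le\delta$, since $\bar\lambda\ge10\lambda_0$.

\begin{lemma}\label{lem:coer}
Assume \eqref{B} and let $f=Pf$. Then $\|\jb{\p_z}^{-2}\Delta_pf\|_3\lesssim t^2\|f\|_3$. If $f_0=0$ and $s\in\{2,3\}$, then
\[
-\jb{\Delta_pf,f}_s\ge ct^2\|f_z\|_s^2 .
\]
\end{lemma}

\begin{proof}
We write $\Delta_pf=t^2W^2f_{zz}+\mathcal Rf$, with
\[
\mathcal Rf=(1+p^2-t^2W^2)f_{zz}+h^2f_{YY}-2hpf_{zY}-hp_Yf_z .
\]
Since $p/t=w/\tau$, we have $\|p/t-W\|_3\lesssim\delta^{1/2}$. Both $f$ and $p-t$ lie in the range of $P$, where $h\p_Y$ has norm at most $M\delta t$. Hence
\[
\|\jb{\p_z}^{-1}\mathcal Rf\|_s\lesssim t^2(\delta^{1/2}+M\delta)\|\jb{\p_z}f\|_s ,
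\]
and the first claim follows. By \eqref{W} and Lemma \ref{lem:A}(ii),
\[
\jb{W^2f_z,f_z}_s\ge(c_0^2-C_W\lambda_0)\|f_z\|_s^2 .
\]
Here $C_W$ depends only on $\sup_\tau\|W-1\|_{\calG^{\bar\lambda}}$. We fix $\lambda_0$ so that $C_W\lambda_0\le c_0^2/2$, and absorb $\mathcal R$ for small $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trunc}]
We assume \eqref{B} and improve it.

\underline{Bounds on $\psi$ and $\phi$.} We have $\nu\p_z^{-1}\omega=\gamma-\alpha\phi_{\neq}$ and $\|\gamma\|_3\lesssim N\|\gamma\|_2\le M^2$. Pairing $P\Delta_p\psi=\omega$ with $\psi$ and using Lemma \ref{lem:coer} gives
\[
\|\psi_z\|_3\lesssim t^{-2}\|\p_z^{-1}\omega\|_3\le C_Mt^{-2}.
\]
Moreover $\mu h\|\{\psi,\phi\}\|_3\lesssim\mu hN\|\psi\|_3\|\phi\|_3$, and $\mu hN=M$. Hence $\|\p_t\phi\|_3\le C_Mt^{-2}$. Since $\int_{t_1}^\infty t^{-2}dt\le\delta$, inequality \eqref{CK} yields
\begin{equation}\label{phi}
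\sup\|\tilde\phi\|_3^2+\int\|\tilde\phi\|_{7/2}^2\,d\tau\le C_M\delta^2 .
\end{equation}

\underline{Bound on $\gamma$.} Let $J=\jb{\p_z}^{-2}\Delta_p\phi$, so that $\|J\|_3\lesssim t^2$. By Lemma \ref{lem:A}(i),
\[
\|\jb{\p_z}^{-2}\{\phi,\Delta_p\phi\}\|_2\lesssim\|\phi\|_3\|J\|_3\lesssim t^2 .
\]
In the same way $\|\jb{\p_z}^{-2}\{\psi,\omega\}\|_2\le C_Mt^{-2}$. Next,
\[
\|hu_{YY}\psi\|_2\lesssim hN\|u\|_3\|\psi\|_2\le C_M\mu^{-1}\tau t^{-2}=C_Mh/t\le C_M\mu h .
\]
After applying $P$, the last term of $\mathcal N$ equals $\alpha\p_t\phi_{\neq}$, which has size $C_Mt^{-2}$. By \eqref{par} we have $1\le\mu^2t^2$ and $t^{-2}\le\mu^3ht^2$. Therefore
\[
\|\jb{\p_z}^{-1}P\mathcal N\|_2\le(C+C_M\mu^2)\mu ht^2\lesssim\mu ht^2 .
\]
Lemma \ref{lem:coer} now gives $\frac{d}{dt}\|\gamma\|_2^2+ct^2\|\gamma\|_2^2\lesssim(\mu h)^2t^2$. Thus $\|\gamma\|_2\le C\mu h$, with $C$ independent of $M$.

\underline{Bound on the mean flow.} The pair $(\tilde u,q)$ solves the system in Lemma \ref{lem:wave}, with $\nu'=\nu\delta^4$ and
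\[
f=w\big((\phi_z^2)_0-g\big)-w(\psi_z^2)_0-\mu h^2(\phi_z\phi_Y-\psi_z\psi_Y)_0-g(1-P)\bar q+\nu\delta^4\bar u_Y .
\]
We bound the five terms in $\|\cdot\|_{7/2}$. By Lemma \ref{lem:A}(i), $z$-derivatives cost nothing under the average. So $\|(\phi_z^2)_0-g\|_s\lesssim\|\tilde\phi\|_s$ for $2\le s\le\frac72$, and the first term is at most
\[
C\tau\|\tilde\phi\|_{7/2}+C\delta^{1/2}\|q\|_{7/2}.
\]
The second term is at most $C_M\tau N^{1/2}t^{-4}\le C_M\delta\tau$. The third is at most $C_Mh(1+\|\tilde\phi\|_{7/2})$, and $h\le\delta\tau$. The last two are at most $C\delta\tau$, by \eqref{bar}. Altogether,
\[
\|f\|_{7/2}\le C_M\tau\big(\delta+\|\tilde\phi\|_{7/2}\big)+C\delta^{1/2}\|q\|_{7/2}.
\]
The last term is absorbed by the dissipation in Lemma \ref{lem:wave}. Hence
\[
\frac{d}{d\tau}\frac{E}{\tau^2}\le C\frac E{\tau^2}+C_M\big(\delta^2+\|\tilde\phi\|_{7/2}^2\big).
\]
Gr\"onwall's inequality and \eqref{phi} give $E\le C_M\delta^2\tau^2$.

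For large $M$ and small $\delta$, both bounds in \eqref{B} are improved. They keep the solution of the ODE bounded, so it extends to time $T$.
\end{proof}

\subsection{Properties of the approximate solution}

\begin{lemma}\label{lem:res}
There is a pressure $\Pi^a$ such that the residuals
\[
R_V=\p_tV^a+V^a\cdot\nabla V^a+\nabla\Pi^a-\nu\Delta V^a-B^a\cdot\nabla B^a,\qquad R_B=\p_tB^a+V^a\cdot\nabla B^a-B^a\cdot\nabla V^a
\]
satisfy
\[
\sup_{[t_1,T]}\|(R_V,R_B)\|_{H^3}+\|(V-V^a,B-B^a)(t_1)\|_{H^3}\le e^{-\theta N/4}.
\]
Every spatial derivative of $\psi^a-\psi$ is at most $e^{-\theta N/4}$ times a constant depending only on its order and on $M$.
\end{lemma}

\begin{proof}
The errors made in \eqref{sys} and in the data at $t_1$ have the form $(1-P)f$, where $\|f\|_{\calG^\theta}$ is at most a power of $h^{-1}$. The same holds for $\Delta_p(\psi^a-\psi)=-(1-P)\Delta_p\psi$. Each Sobolev norm of such a function is at most a power of $h^{-1}$ times $e^{-\theta N/2}$.

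Changing between $(z,Y)$ and $(x,y)$ costs powers of $h^{-1}$, because $t\le\tau_*h^{-2}$. Also, $\Delta^{-1}$ is bounded on nonzero $x$-modes. This bounds $\psi^a-\psi$. It therefore bounds the errors $r_\phi,r_\omega,r_u$ in the three equations \eqref{sys} with $\psi^a$ in place of $\psi$.

Now $R_B=\mu\nabla^\perp r_\phi$. If $\Pi^a$ is chosen by the Leray projection, then $R_V=h^{-1}r_ue_1+\mu\nabla^\perp\Delta^{-1}r_\omega$. Since $N\ge h^{-1}$, the factor $e^{-\theta N/4}$ absorbs all powers of $h^{-1}$.
\end{proof}

In the rest of this section we drop the superscript $a$, and we put
\[
D=B\cdot\nabla=\alpha\p_z+\mu h\{\phi,\cdot\},\qquad D_t=\p_t+V\cdot\nabla=\p_t|_{z,Y}+\mu h\{\psi,\cdot\},\qquad F=DB .
\]
We write $f=O(r)$ if each $(z,Y)$-derivative of $f$ is bounded by $r$ times a constant depending on its order and on $M$. The operators $\p_x$ and $D$ preserve such bounds, while $\p_y$ costs a factor $t$. Proposition \ref{prop:trunc} and \eqref{W} give
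\begin{gather*}
\phi=O(1),\qquad \psi,\ \p_t\phi=O(t^{-2}),\qquad \gamma=O(\mu h),\qquad p=O(t),\qquad p^{-1}=O(t^{-1}),\\
\p_tp=\p_yU=\bar w_\tau+O(\delta),\qquad \p_y^2U=O(h).
\end{gather*}

Although $\nabla V$ is bounded, both $\nabla^2V$ and the Lorentz force $F$ can have size $\mu t\sim h^{-1}$. The next lemma shows that their large parts are given by a single function.

\begin{lemma}\label{lem:struct}
Let $H=-\alpha\mu\phi/(\nu p)$ and $K=\p_y^2H$. Then
\begin{gather*}
\nabla V=\bar w_\tau e_1\otimes e_2+O(\mu+\delta),\qquad D\nabla V,\ \p_xV=O(\mu),\qquad \p_xB,\ K=O(\mu t),\\
H,\ DH,\ D_tH=O(\mu/t),\qquad \nabla H,\ D\nabla H,\ D_t\nabla H=O(\mu),\\
\p_y^2V^x=K+O(\mu),\qquad F=-\nu Ke_1+O(\mu).
\end{gather*}
All second derivatives of $V$ and $H$, other than $\p_y^2V^x$ and $\p_y^2H$, are $O(\mu)$.
\end{lemma}

\begin{proof}
The first two lines and the last sentence follow from the bounds above and the identity $D_t\nabla H=\nabla D_tH-(\nabla V)^T\nabla H$.

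Since $B^y=\mu\phi_z$, we have $\p_yH=\frac\alpha\nu B^y+O(\mu h/t)$. Hence $K=\frac\alpha\nu\p_yB^y+O(\mu h)$. Using $\nu\omega=\gamma_z-\alpha\phi_z$ and $\mu ht\le\tau_*$, we get
\[
\p_y^2V^x=\p_y^2U-\mu\p_y\omega+\mu\p_y\psi_{zz}=\tfrac\alpha\nu\p_yB^y+O(\mu).
\]
Finally, $F=\alpha\p_xB+\mu h\{\phi,B\}$. The second term is $O(\mu^2ht)=O(\mu)$. In the first, $\p_xB^y=O(\mu)$ and $\p_xB^x=-\p_yB^y$.
\end{proof}

We take $\mu$ and $\delta$ so small that each of the finitely many terms $O(\mu)$ and $O(\delta)$ used below is at most $1$. Then $C_0$ denotes a constant that is \emph{independent of $M$}. We also fix $\Lambda=h^{-n_0}$, with $n_0$ an absolute constant, such that $1+\|\nabla V\|_{W^{4,\infty}}+\|B\|_{W^{5,\infty}}\le\Lambda$. Norms without a subscript are $L^2$ norms in $(x,y)$.

\subsection{The displacement estimate}
Write the true solution as $(V+\tilde v,B+\tilde b)$. For vector fields let $[X,X']=X\cdot\nabla X'-X'\cdot\nabla X$. Then
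\begin{equation}\label{pert}
\begin{aligned}
D_t\tilde v+\tilde v\cdot\nabla V+\nabla\pi&=\nu\Delta\tilde v+D\tilde b+\tilde b\cdot\nabla B+f_1,& f_1&=\tilde b\cdot\nabla\tilde b-\tilde v\cdot\nabla\tilde v-R_V,\\
\p_t\tilde b+[V,\tilde b]&=[B,\tilde v]+f_2,& f_2&=[\tilde b,\tilde v]-R_B .
\end{aligned}
\end{equation}
A direct energy estimate would give the useless growth rate $\|\nabla B\|_{L^\infty}$. We introduce instead the divergence-free displacement $\xi$ and a remainder $\rho$ by
\[
\p_t\xi+[V,\xi]=\tilde v,\qquad \xi(t_1)=0,\qquad \rho=\tilde b-[B,\xi].
\]
The Jacobi identity and the product rule give
\begin{gather}
\p_t\rho+[V,\rho]=f_2-[R_B,\xi],\label{rho}\\
D\tilde b+\tilde b\cdot\nabla B=D^2\xi-\xi\cdot\nabla F+D\rho+\rho\cdot\nabla B .\label{Lor}
\end{gather}
The term $D^2\xi$ has a good sign. The remaining obstruction is $K$, which appears both in $F$ and in $\nabla^2V$. One correction of the velocity removes it from both. Let $Q=\exp(t^{-2}\p_x^2)$ and
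\[
\sigma=\nabla^\perp(HQ\xi^y)=(Q\xi^y)\nabla^\perp H+H\p_xQ\xi,\qquad \varphi=\tilde v-\sigma .
\]
The second formula for $\sigma$ uses $\nabla^\perp\xi^y=\p_x\xi$. The field $\varphi$ is divergence free.

\begin{lemma}\label{lem:corr}
For $X\in\{D,D_t\}$,
\[
\|\sigma\|\le\|\xi\|,\qquad \|\nabla\sigma+K\xi^y\,e_1\otimes e_2\|\le\|\xi\|_{H^1},\qquad \|X\sigma\|\le\|X\xi\|+\|\xi\|_{H^1}.
\]
\end{lemma}

\begin{proof}
We prove each bound with an extra factor $C_M\mu$. On $L^2$ we have $\|Q\|\le1$, $\|\p_xQ\|\le t$ and $\|(1-Q)f\|\le t^{-1}\|\p_xf\|$. Since $H=O(\mu/t)$ and $\nabla H=O(\mu)$, the first bound follows.

In $\nabla\sigma$, every term is at most $C_M\mu\|\xi\|_{H^1}$, except for $-(Q\xi^y)K\,e_1\otimes e_2$. Also $\|K(1-Q)\xi^y\|\le C_M\mu\|\p_x\xi\|$. This gives the second bound.

The operator $Q$ is convolution in $x$ with a Gaussian of width $t^{-1}$. So, for any function $a$,
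\[
t\|[a,Q]f\|+\|[a,\p_xQ]f\|\le C\|\p_xa\|_{L^\infty}\|f\| .
\]
Moreover $t\|\p_tQ\|+\|\p_x\p_tQ\|\le C$, and $|\p_xB|,|\p_xV|\le t$. Thus
\[
\|[X,Q]\xi\|+t^{-1}\|[X,\p_xQ]\xi\|\le C\|\xi\|_{H^1}.
\]
The third bound follows from Lemma \ref{lem:struct} and
\[
X\sigma=(QX\xi^y+[X,Q]\xi^y)\nabla^\perp H+(Q\xi^y)X\nabla^\perp H+(XH)\p_xQ\xi+H(\p_xQX\xi+[X,\p_xQ]\xi).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:E1}
The energy $E_1=\|\varphi\|^2+\|D\xi\|^2+\|\xi\|_{H^1}^2+\Lambda^2\|\rho\|^2$ satisfies
\[
\tfrac{d}{dt}E_1\le C_0E_1+C_0\Lambda^2\|(f_1,f_2)\|^2,\qquad \|(\tilde v,\tilde b)\|^2\le C_0\Lambda^2E_1 .
\]
\end{lemma}

\begin{proof}
The second bound follows from $\tilde v=\varphi+\sigma$ and $\tilde b=D\xi-\xi\cdot\nabla B+\rho$. For the first, we treat the parts of $E_1$ in turn.

\underline{The displacement.} We have $D_t\xi=\varphi+r$, with $r=\sigma+\xi\cdot\nabla V$. In $\nabla r$, the term $-K\xi^y$ from $\nabla\sigma$ cancels the large part of $\xi^y\p_y^2V^x$. By Lemmas \ref{lem:struct} and \ref{lem:corr},
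\[
\|r\|_{H^1}\le C_0\|\xi\|_{H^1},\qquad \|Dr\|\le C_0(\|D\xi\|+\|\xi\|_{H^1}).
\]
Since $[D_t,D]=R_B\cdot\nabla$, it follows that
\begin{equation}\label{xi}
\tfrac12\tfrac{d}{dt}\big(\|D\xi\|^2+\|\xi\|_{H^1}^2\big)\le\jb{D\xi,D\varphi}+C_0E_1^{1/2}\|\nabla\varphi\|+C_0E_1 .
\end{equation}

\underline{The velocity.} We test the first equation in \eqref{pert} with $\varphi$ and use \eqref{Lor}. This gives
\begin{align*}
\tfrac12\tfrac d{dt}\|\varphi\|^2+\nu\|\nabla\varphi\|^2+\jb{D\xi,D\varphi}
={}&-\nu\jb{\nabla\sigma,\nabla\varphi}+\jb{F,\xi\cdot\nabla\varphi}-\jb{\rho,D\varphi}\\
&+\jb{\rho\cdot\nabla B-D_t\sigma-\tilde v\cdot\nabla V+f_1,\varphi}.
\end{align*}
By Lemma \ref{lem:corr} and the definition of $\Lambda$, the last two terms are at most $C_0E_1^{1/2}\|\nabla\varphi\|+C_0E_1+\|f_1\|^2$. Up to an error $C_0\|\xi\|_{H^1}\|\nabla\varphi\|$, the first two terms equal
\[
\nu\int K\xi^y\p_y\varphi^x-\nu\int K\big(\xi^x\p_x\varphi^x+\xi^y\p_y\varphi^x\big)=-\nu\int\p_y^2H\,\xi^x\p_x\varphi^x .
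\]
Integrating by parts in $y$ and then in $x$, we find
\[
\int\p_y^2H\,\xi^x\p_x\varphi^x=-\int\p_yH\,\p_y\xi^x\,\p_x\varphi^x+\int\p_x(\p_yH\,\xi^x)\,\p_y\varphi^x .
\]
This is also at most $C_0\|\xi\|_{H^1}\|\nabla\varphi\|$. When we add \eqref{xi}, the terms $\jb{D\xi,D\varphi}$ cancel. The factors $\|\nabla\varphi\|$ are absorbed by the viscosity.

\underline{The remainder.} By Lemma \ref{lem:res}, $\Lambda\|R_B\|_{W^{1,\infty}}\le1$. So \eqref{rho} gives $\frac d{dt}\Lambda^2\|\rho\|^2\le C_0E_1+\Lambda^2\|f_2\|^2$.
\end{proof}

\subsection{Closing the estimates}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
Let $E_2=\|(\tilde v,\tilde b)\|_{H^3}^2$, and suppose that $E_2\le\Lambda^{-12}$. This holds at $t_1$, by Lemma \ref{lem:res}.

We perform the $H^3$ estimate on \eqref{pert}. The top-order terms containing $D$ cancel. The nonlinear terms contribute at most $C_0E_2^{3/2}$. In the linear terms, three derivatives fall on both factors $\tilde b$ only with the coefficient $\nabla V$. Hence
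\begin{align*}
\tfrac12\tfrac d{dt}E_2+\nu\|\nabla\tilde v\|_{H^3}^2\le{}&C_0E_2+\|(R_V,R_B)\|_{H^3}^2\\
&+C_0\Lambda\big(\|\tilde v\|_{H^3}^2+\|\tilde v\|_{H^3}\|\tilde b\|_{H^3}+\|\tilde b\|_{H^3}\|\tilde b\|_{H^2}\big).
\end{align*}
By interpolation, the second line is at most $\nu\|\nabla\tilde v\|_{H^3}^2+C_0E_2+C_0\Lambda^8\|(\tilde v,\tilde b)\|^2$. Also $\|(f_1,f_2)\|^2\le C_0(E_2^2+e^{-\theta N/2})$. By Lemmas \ref{lem:res} and \ref{lem:E1}, the total energy $\mathcal E=E_2+\Lambda^{10}E_1$ therefore satisfies
\[
\tfrac d{dt}\mathcal E\le C_0\mathcal E+C_0\Lambda^{12}e^{-\theta N/2},\qquad \mathcal E(t_1)\le C_0\Lambda^{12}e^{-\theta N/2}.
\]
Consequently,
\[
\mathcal E(t)\le C_0\Lambda^{12}\exp\Big(\frac{C_0\tau_*-\theta M/2}{\mu h}\Big).
\]
Neither $C_0$ nor $\theta$ depends on $M$, so we may take $M\ge2(C_0\tau_*+1)/\theta$. Then $\mathcal E\le e^{-1/(2h)}$ for small $h$. This improves the assumption on $E_2$, and the solution continues up to time $T$.
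\end{proof}

\section{Nonlinear Instability: Reversal and Amplification of the Shear}\label{sec:inst}

By Theorem \ref{thm:eff}, it suffices to exhibit each effect for \eqref{eff} before the time $\tau_c$.

\begin{prop}\label{prop:rev}
If $g\not\equiv0$ and $\int Y^2g\,dY<\infty$, then $\bar w_\tau(\tau_*,Y_*)<0$ for some $\tau_*<\tau_c$ and $Y_*\in\R$.
\end{prop}

\begin{proof}
Suppose first that $\tau_c<\infty$. Since $\bar w\to\tau$ as $|Y|\to\infty$, there is $Y_*$ with $\bar w(\tau_c,Y_*)=0$. At earlier positive times $\bar w(\tau,Y_*)>0$, and the claim follows.

It remains to exclude the case that $\tau_c=\infty$ and $\bar w_\tau\ge0$ everywhere. The energy $\mathcal H=\int\bar u^2+g\bar w^2$ satisfies
\[
\mathcal H_\tau=2\int g\bar w\le2\|g\|_{L^1}^{1/2}\mathcal H^{1/2},
\]
so $\mathcal H\le\|g\|_{L^1}\tau^2$. Let $m=\int_0^\tau g\bar w\,d\tau'\ge0$. Then $m_Y=\bar u$ and $m_{YY}=\bar w_\tau-1\ge-1$.

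Choose $Y_0$ with $g(Y_0)>0$. Since $\bar w$ is positive and nondecreasing in time, there is $c>0$ such that $m(\tau,Y_0)\ge r^2:=c\tau$ for $\tau\ge2$. For $|s|\le r$, the bound $m_{YY}\ge-1$ gives
\[
m(\tau,Y_0+s)+m(\tau,Y_0-s)\ge2m(\tau,Y_0)-s^2\ge r^2 .
\]
We integrate over $r/2\le s\le r$ and apply the Cauchy--Schwarz inequality:
\[
\frac{r^3}2\le\int_{|Y-Y_0|\ge r/2}m\,dY\le C\tau^2\Big(\int_{|Y-Y_0|\ge r/2}g\,dY\Big)^{1/2}=o(\tau^2/r)=o(r^3).
\]
This is a contradiction as $\tau\to\infty$.
\end{proof}

For $g=1+Y^2$, the equation $\bar w_{\tau\tau}=(g\bar w)_{YY}$ has the solution $\sinh(\sqrt2\tau)/\sqrt2$, whose shear grows exponentially. A slow cutoff preserves this behavior.

\begin{prop}\label{prop:amp}
Let $s=\operatorname{arsinh}Y$, $\chi=e^{-\vartheta^2s^2}$ and $g=(1+Y^2)\chi$. For every $\tau_*>0$ and all small enough $\vartheta>0$,
\[
\tau_c>\tau_*\qquad\text{and}\qquad \bar w_\tau(\tau_*,0)\ge\cosh(\sqrt2\tau_*)-1 .
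\]
\end{prop}

\begin{proof}
The function $g$ is a Schwartz function, and by the equation so is $\bar w-\tau$. In the variable $s$ we have $\bar w_{\tau\tau}=\mathcal L\bar w$, where
\[
\mathcal Lf=(\chi f)_{ss}+3\tanh(s)(\chi f)_s+2\chi f=(\chi f_s)_s+b_1f_s+b_0f .
\]
Uniformly for $\vartheta\le1$, we have $|b_1|+|\chi'|\le C\sqrt\chi$, and $b_0,b_0',b_1',\chi''$ are bounded.

The function $w^0=\sinh(\sqrt{2\chi}\,\tau)/\sqrt{2\chi}\ge\tau$ is smooth in $(\tau,\chi)$ and solves $w^0_{\tau\tau}=2\chi w^0$. Hence $r=\mathcal Lw^0-w^0_{\tau\tau}$ satisfies $\|r\|_{H^1_s}\le C\vartheta^{1/2}$ on $[0,\tau_*]$.

The difference $e=\bar w-w^0$ solves $e_{\tau\tau}=\mathcal Le+r$ with zero data. We have
\[
(\mathcal Le)_s=(\chi e_{ss})_s+(b_1+\chi')e_{ss}+(\chi''+b_1'+b_0)e_s+b_0'e .
\]
So the energy
\[
\mathcal H=\|e\|_{H^1_s}^2+\|e_\tau\|_{H^1_s}^2+\|\sqrt\chi\,e_s\|_{L^2_s}^2+\|\sqrt\chi\,e_{ss}\|_{L^2_s}^2
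\]
obeys $\mathcal H_\tau\le C\mathcal H+C\vartheta$. For small $\vartheta$ it follows that $|e_\tau|\le\frac12$ on $[0,\tau_*]$. Hence $\bar w\ge\tau/2$ there. Since $w^0_\tau(\tau,0)=\cosh(\sqrt2\tau)$, both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
Let $g$ be as in Proposition \ref{prop:amp} and put $\Theta=\sqrt{2g}$. This function is holomorphic in $|\operatorname{Im}Y|<1$ and decays faster than any power on each smaller strip. So $\Theta\in\calG^{1/2}$. Lemma \ref{lem:lin}(iii) provides profiles with $\phi_\infty=\Theta\cos z$, and these produce the given $g$.

For (i), we take $\tau_*$ from Proposition \ref{prop:rev}. For (ii), we take $\cosh(\sqrt2\tau_*)\ge R+3$ and $\vartheta$ small. In either case there is an interval $I_0$ on which $\bar w_\tau(\tau_*)\le-2c$, respectively $\bar w_\tau(\tau_*)\ge R+1$.

Fix $\delta$ so small that the error in Theorem \ref{thm:eff} is negligible in these inequalities for all small $\mu$. Then (i), respectively (ii), holds at $T=\tau_*/(\mu h)$ on $I=h^{-1}I_0$. On $\T\times I$ the derivative $\p_yv^x$ has a fixed sign and modulus at least $1$. So $\|v(T)\|_{L^\infty}\ge|I|/2$. Since $\bar w(\tau_*)>0$, and after decreasing $\delta$ if necessary, Theorem \ref{thm:eff} also gives
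\[
\|b(T)\|_{L^\infty}\gtrsim h^{-1},\qquad \|j(T)\|_{L^\infty}\gtrsim\mu^{-1}h^{-2}.
\]
The profiles contain only the modes $k=\pm1$. For $h\lambda\le\frac14$, the data \eqref{data} thus have $\calG^\lambda$ norm at most $C\mu h^{-1/2}=C\delta^{-2}\mu^{1/2}$. We choose $\mu$ to be a small fixed multiple of $\eps^2$. Then $h$ is comparable to $\eps^2$ and $T$ to $\eps^{-4}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
We use the standard consequence of the $H^3$ energy estimate for differences. Suppose that a pair bounded in $C([0,T];H^4)$ solves the equations for $(v,b)$ up to an error that is small in $L^1_tH^3$. Then data close to it in $H^3$ give a solution on $[0,T]$ that stays close to it in $H^3\subset W^{1,\infty}$.

For $m\in\mathbb N$, let $\mathcal O_m^+\subset X$ be the set of data for which $v$, $b$ and $\nabla^\perp\cdot v$ all have $L^\infty$ norm larger than $m$ at some time $t>m$ in the lifespan. Let $\mathcal O_m^-$ be the set of data for which $\inf\p_yV^x(t)<0$ at some such time. These sets are open, by the stability statement.

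We claim that every datum with a global solution $(v_1,b_1)$ lies in the closure of $\mathcal O_m^\pm$. Theorem \ref{thm:inst} provides a datum in $\mathcal O_m^\pm$ that is arbitrarily small in $X$. Let $(v_2,b_2)$ be its solution, up to the time $T>m$ at which the condition holds. By Galilean invariance,
\[
(v_2^L,b_2^L)(t,x,y)=(v_2,b_2)(t,x-Lt,y-L)
\]
is again a solution, and its datum has the same norm in $X$.

The trajectories of both solutions on $[0,T]$ are compact in $H^4$. Hence the cross terms $v_1\cdot\nabla v_2^L$, $b_2^L\cdot\nabla v_1$, and so on, tend to zero in $C([0,T];H^3)$ as $L\to\infty$. The solution starting from the sum of the two data therefore exists on $[0,T]$ for large $L$. Its distance from $(v_1+v_2^L,b_1+b_2^L)$ tends to zero in $W^{1,\infty}$. Since $v_1$, $b_1$ and $\nabla v_1$ vanish as $|y|\to\infty$, the sum of the data belongs to $\mathcal O_m^\pm$ for large $L$. This proves the claim.

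The sets $\mathcal O_m^\pm\cup(X\setminus\overline{\mathcal O_m^\pm})$ are open and dense, so their intersection is residual. By the claim, a datum in this intersection with a global solution belongs to every $\mathcal O_m^\pm$.
\end{proof}

\appendix
\section{Fourier Weights}

\begin{lemma}\label{lem:A}
Let $\theta\le\lambda\le\lambda_0$.
\begin{enumerate}
\item[(i)] Let $2\le s\le5$, and let $i_1,i_2\ge0$ be integers with $i_1+i_2\le i\le2$. Then, with a constant depending on $\theta$ and $\lambda_0$,
\[
\|\jb{\p_z}^{-i}(\p_z^{i_1}f\,\p_z^{i_2}f')\|_s\lesssim\|f\|_s\|f'\|_2+\|f\|_2\|f'\|_s .
\]
The same holds with $\jb{\p_z}$ in place of $\p_z$.
\item[(ii)] Let $a=a(Y)$, $0\le s\le3$ and $|r|\le\frac12$. Then, with an absolute constant $C$,
\[
\|\jb{\p_Y}^r[A_s,a]f\|_{L^2}\le C\lambda\,\|\jb\eta^2e^{4\lambda|\eta|}\hat a\|_{L^1}\,\|\jb{\p_Y}^rA_sf\|_{L^2}.
\]
\end{enumerate}
\end{lemma}

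\begin{proof}
For (i), let $k=k_1+k_2$ and $n=|k_1|+|k_2|-|k|\ge0$. Then $|k_1|,|k_2|\le|k|+n$, so
\[
\jb k^{-i}\jb{k_1}^{i_1}\jb{k_2}^{i_2}\lesssim\jb n^2\lesssim e^{\lambda n}.
\]
Also $|\zeta|+n\le|\zeta_1|+|\zeta_2|$. The claim follows from Young's inequality and $\jb\zeta^{-2}\in L^2(\mathbb Z\times\R)$.

For (ii), the function $\log A_s$ is $4\lambda$-Lipschitz in $\eta$. Hence
\[
|A_s(k,\eta)-A_s(k,\eta')|\le4\lambda|\eta-\eta'|e^{4\lambda|\eta-\eta'|}A_s(k,\eta').
\]
We conclude by $\jb\eta^r\le2\jb{\eta-\eta'}\jb{\eta'}^r$ and Young's inequality.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} T.~Alazard, A.~R.~Said, \emph{Generic small-scale creation in the two-dimensional Euler equation}, arXiv:2603.13079.
\bibitem{BBCD} J.~Bedrossian, R.~Bianchini, M.~Coti Zelati, M.~Dolce, \emph{Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations}, Comm. Pure Appl. Math. 76 (2023).
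\bibitem{BM} J.~Bedrossian, N.~Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015).
\bibitem{CHZ} Y.~Cai, B.~Han, N.~Zhao, \emph{Global nonlinear stability of the 2D incompressible viscous non-resistive MHD under sheared magnetic field}, arXiv:2606.29160.
\bibitem{DM} Y.~Deng, N.~Masmoudi, \emph{Long time instability of the Couette flow in low Gevrey spaces}, arXiv:1803.01246.
\bibitem{Dolce} M.~Dolce, \emph{Stability threshold of the 2D Couette flow in a homogeneous magnetic field using symmetric variables}, Comm. Math. Phys. 405 (2024).
\bibitem{DKZ} M.~Dolce, N.~Knobel, C.~Zillinger, \emph{Large norm inflation of the current in the viscous, non-resistive magnetohydrodynamics equations}, arXiv:2410.22804.
\bibitem{DE} T.~D.~Drivas, T.~M.~Elgindi, \emph{Singularity formation in the incompressible Euler equation in finite and infinite time}, arXiv:2203.17221.
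\bibitem{FR} E.~Frieman, M.~Rotenberg, \emph{On hydromagnetic stability of stationary equilibria}, Rev. Mod. Phys. 32 (1960).
\bibitem{GMT} A.~D.~Gilbert, J.~Mason, S.~M.~Tobias, \emph{Flux expulsion with dynamics}, J. Fluid Mech. 791 (2016).
\bibitem{Gre} E.~Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Hani} Z.~Hani, \emph{Long-time instability and unbounded Sobolev orbits for some periodic nonlinear Schr\"odinger equations}, Arch. Ration. Mech. Anal. 211 (2014).
\bibitem{HSB} D.~N.~Hosking, A.~A.~Schekochihin, S.~A.~Balbus, \emph{Elasticity of tangled magnetic fields}, arXiv:2006.15141.
\bibitem{K1} N.~Knobel, \emph{Sobolev stability for the 2D MHD equations in the non-resistive limit}, arXiv:2401.12548.
\bibitem{K2} N.~Knobel, \emph{Ideal magnetohydrodynamics around Couette flow: long time stability and vorticity-current instability}, arXiv:2410.21835.
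\bibitem{LO} C.~D.~Levermore, M.~Oliver, \emph{Analyticity of solutions for a generalized Euler equation}, J. Differential Equations 133 (1997).
\bibitem{LXZ} F.~Lin, L.~Xu, P.~Zhang, \emph{Global small solutions of 2-D incompressible MHD system}, J. Differential Equations 259 (2015).
\bibitem{Liss} K.~Liss, \emph{On the Sobolev stability threshold of 3D Couette flow in a uniform magnetic field}, Comm. Math. Phys. 377 (2020).
\bibitem{Mof} H.~K.~Moffatt, \emph{Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology. Part 2}, J. Fluid Mech. 166 (1986).
\bibitem{Nei} A.~I.~Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech. 48 (1984).
\bibitem{OP} G.~I.~Ogilvie, M.~R.~E.~Proctor, \emph{On the relation between viscoelastic and magnetohydrodynamic flows and their instabilities}, J. Fluid Mech. 476 (2003).
\bibitem{WYZ} J.~Wu, T.~Yu, N.~Zhu, \emph{Stability threshold of Couette flow for two-dimensional MHD equations on the infinite channel}, arXiv:2611.20571.
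\bibitem{ZZ} W.~Zhao, R.~Zi, \emph{Asymptotic stability of Couette flow in a strong uniform magnetic field for the Euler-MHD system}, arXiv:2305.04052.
\end{thebibliography}

\end{document}
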